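\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\eqdef}{\overset{\mbox{\tiny def}}{=}}
\newcommand{\Far}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\um}{\underline{m}}
\newcommand{\sep}{\par\noindent\hrulefill\par\medskip}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
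\title[Naked Singularities for the Einstein-Maxwell-Born-Infeld System]{Stable Formation of Locally Naked Singularities and the Failure of Strong Cosmic Censorship for the Einstein-Maxwell-Born-Infeld System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large solutions of the Einstein equations coupled to Maxwell-Born-Infeld electromagnetism, a nonlinear model whose plane waves do not steepen into shocks. Speck proved that Minkowski spacetime is globally stable for this system. We show that there is also a nonempty open set of smooth, asymptotically flat data on $\mathbb{R}^3$, with no symmetry assumption and with arbitrarily small ADM mass, for which the scalar curvature blows up in finite time. The blowup occurs along a smooth spacelike surface, and we determine its rate. For all of these data, the maximal globally hyperbolic development has a proper smooth extension that solves the field equations and from which the singularity is visible. Strong cosmic censorship therefore fails for the system, even in the class of smooth solutions. With gravity switched off, we obtain stable blowup of the energy density for the Maxwell-Born-Infeld equations in Minkowski spacetime. The proof combines anisotropic, degenerate energy estimates in coordinates transported by the energy flow with nondegenerate estimates along characteristics.
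\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:Intro}

The Einstein-Maxwell-Born-Infeld (EMBI) system for a Lorentzian metric $g$ and a two-form $\Far$ in $1+3$ dimensions is
\begin{equation}\label{E:EMBI}
R_{\lambda\nu}-\tfrac12 g_{\lambda\nu}R=\varkappa T_{\lambda\nu},\qquad \rd\Far=0,\qquad \nabla_\lambda\frac{\partial\mathscr{L}}{\partial\Far_{\lambda\nu}}=0 .
\end{equation}
Here $\mathscr{L}=1-\big(\det(g+\Far)/\det g\big)^{1/2}$ is the Lagrangian of Born and Infeld \cite{BI}, and $T$ is its energy-momentum tensor, which satisfies the dominant energy condition. All positive values of $\varkappa$ are equivalent: if $(g,\Far)$ solves \eqref{E:EMBI}, then $(\varkappa g,\varkappa\Far)$ solves the system with coupling constant $1$. When $\varkappa=0$ and $g$ is flat, \eqref{E:EMBI} is the Maxwell-Born-Infeld (MBI) system.

Speck \cite{Sp14} proved that small data for \eqref{E:EMBI} launch geodesically complete solutions. Our subject is what can happen without the smallness assumption. The results are summarized below; the precise statements are in Section \ref{S:Main}.

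\begin{quote}
\textbf{Main Results.} Let $\varkappa=1$. There is a nonempty open set of smooth, complete, asymptotically flat initial data on $\mathbb{R}^3$, containing data of arbitrarily small ADM mass, with the following properties. The scalar curvature and the electromagnetic energy density blow up in finite time along a smooth spacelike two-surface. The maximal globally hyperbolic development is a proper subset of a smooth solution of \eqref{E:EMBI}, and the singularity is visible from points of that solution. The blowup of the energy density also occurs for an open set of smooth, finite-energy data for the MBI system.
\end{quote}

An initial data set consists of a Riemannian metric $\gamma$, a symmetric two-tensor $K$, and vectorfields $D$ and $B$, the electric displacement and the magnetic induction. With $h\eqdef(1+|D|^2+|B|^2+|D\times B|^2)^{1/2}$, the energy density is $h-1$, and the constraints are
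\begin{equation}\label{E:Constraints}
\begin{gathered}
R_\gamma-|K|^2+(\tr K)^2=2\varkappa(h-1),\qquad \dv K-\rd\tr K=-\varkappa\, D\times B,\\
\dv D=\dv B=0 .
\end{gathered}
\end{equation}
\emph{Strong cosmic censorship} is the assertion that for generic asymptotically flat data, the maximal globally hyperbolic development is inextendible; see \cite{Ch99b}. Its weakest version only rules out smooth extensions that solve the field equations. For \eqref{E:EMBI}, even this version fails on an open set.

\begin{remark}
Our fields have size comparable to Born's field strength in a small ball, so they are not small in the norm of \cite{Sp14}. The singularity is driven by the matter, and the metric remains $C^{1,1/3}$ up to it. Our results thus have no bearing on cosmic censorship in vacuum. We prove that the singularity is \emph{locally} naked. We do not prove that it is visible from null infinity.
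\end{remark}

\subsection{Comparison with previous work}

\subsubsection{Mathematical comparisons}
The stability theorem \cite{Sp14} builds on \cite{CK,LR} and on the flat result \cite{Sp12}; see \cite{Sh} for recent work on the borderline decay rate. Much less is known about large MBI fields. The plane symmetric equations become linear in mass coordinates, and some of their solutions reach infinite energy density in finite time; see Brenier \cite{Br} and Neves-Serre \cite{NS}. Eggers and Hoppe \cite{EH} describe related singularities of strings and membranes. We are not aware of an earlier proof that MBI blowup survives perturbations that break the symmetry, or that it survives the coupling to gravity.

Without symmetry, there is a large theory of \emph{shock} formation, in which the solution stays bounded and its gradient blows up. It begins with Alinhac \cite{Al99} and Christodoulou \cite{Ch07}, and includes \cite{SHLW,LS,BSV,AS,SV}. It rests on genuine nonlinearity, which the MBI system lacks. In our solutions the field itself is unbounded, and all electromagnetic speeds normal to the front coalesce. Moreover, gravitational waves are faster than the front. The multi-speed result \cite{Sp18} requires the singular wave to be the fastest one, and it is noted there that new ideas would be needed otherwise.

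Naked singularities are known for spherically symmetric dust \cite{YSM,Ch84}. Ours resemble the shell crossings of \cite{YSM}. They are also known for the spherically symmetric scalar field \cite{Ch94}, where they are unstable \cite{Ch99a}, and in vacuum \cite{RSR}. None of these constructions yields an open set of data without symmetry. The Kerr Cauchy horizon is stable in $C^0$ \cite{DL}, but it is expected to be generically singular in higher regularity.

\subsubsection{Connections to the ``divergence'' problem}
Boillat \cite{Bo} singled out the MBI model by the absence of birefringence and of shock formation in its plane waves. It is the leading candidate in Kiessling's program \cite{Ki} for an electrodynamics without divergences, which was a motivation for \cite{Sp14}. Gibbons \cite[Section 9.1]{Gi} suggested that, as for Yang-Mills fields, regular finite-energy MBI data might always have regular global evolutions. The plane symmetric examples left room for this to be true generically, or for gravity to hide the singularities from all observers. Our results exclude both possibilities.

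\subsection{Discussion of the analysis}

\subsubsection{The mechanism}
We use the variables of Brenier and Yong \cite{Br,BY}. They include $\tau=1/h$, and in them the electromagnetic equations remain symmetric hyperbolic at $\tau=0$. We replace $x^1$ with a coordinate $\eta$ that is transported by the flow of energy. The Jacobian $\mu=\partial x^1/\partial\eta$ is comparable to $\tau$, and the singularity is the vanishing of $\mu$. In the new coordinates the electromagnetic equations have regular coefficients, but they lose a spatial derivative. The gravitational equations have a source of size $1/\mu$ and speeds of size $1/\mu$.

\subsubsection{Two levels of estimates}
As in \cite{Ch07}, we allow high-order norms to blow up. We avoid the derivative loss with Alinhac's good unknown \cite{Al89}. If $\sigma$ denotes the remaining time, then isotropic estimates would cost $\sigma^{-1}$ per derivative, which is just too much. We instead weight time and space derivatives differently. Since $\mu\ge0$, its spatial gradient is $O(\mu^{1/2})$, and we use this to show that a spatial derivative costs only $\sigma^{-4/5}$. All other critical terms contribute $O(\sqrt n)$ to the exponent at order $n$. Interpolation with a very high norm, in the spirit of \cite{BSV}, then shows that losing one spatial derivative costs an integrable factor. We can therefore estimate the low-order norms along one-dimensional characteristics. Gravitational waves cross the region where $\mu$ is small so quickly that $1/\mu$ is integrable along them.

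\subsubsection{The Cauchy horizon}
The solution turns out to be smooth in the new coordinates up to the surface where $\mu$ first vanishes. Following \cite{AS}, we call this surface the \emph{crease}. Any smooth extension in these coordinates solves the equations to infinite order, and we correct it outside of a thin timelike wedge. The light rays that leave the crease stay outside of the wedge, and they generate a Cauchy horizon.

\subsection{Outline of the article}
\begin{itemize}
\item In Section \ref{S:Notation}, we fix notation.
\item In Section \ref{S:Reduced}, we derive a reduced system that is symmetric hyperbolic up to $\tau=0$.
\item In Section \ref{S:Geometric}, we introduce the background and the geometric coordinates.
\item In Sections \ref{S:Energy} and \ref{S:Pointwise}, we prove the high-order and low-order estimates.
\item In Section \ref{S:Crease}, we construct the solution up to the crease.
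\item In Section \ref{S:Beyond}, we continue it past the crease.
\item In Section \ref{S:Main}, we prove the main theorems.
\end{itemize}

\section{Notation}\label{S:Notation}
This section lists our conventions.
\sep
\begin{itemize}
\item We write $t=x^0$, $x=(x^1,y)$, and $y=(x^2,x^3)$. The Minkowski and Euclidean metrics are $m$ and $\um$.
\item Indices take the values $\lambda,\nu\in\{0,1,2,3\}$, $i,j\in\{1,2,3\}$, $I\in\{2,3\}$, and $a\in\{0,2,3\}$. Repeated indices are summed.
\item $\partial_\lambda$ denotes a derivative in the coordinates $(t,x)$, and $Z_\lambda$ a derivative in the geometric coordinates $(t,\eta,y)$. For a multi-index $\alpha=(\alpha_0,\dots,\alpha_3)$, we set
\[
[\alpha]\eqdef\tfrac45|\alpha|+\tfrac14\alpha_0 .
\]
The unit multi-indices are denoted by $1_\lambda$.
\item $\|\cdot\|$ is the $L^2(\rd\eta\,\rd y)$ norm at fixed time. The $C^l$ norm on a spacetime region includes time derivatives.
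\item $P\approx Q$ means $C^{-1}Q\le P\le CQ$, and $O(s^\infty)$ means $O(s^p)$ for every $p$.
\end{itemize}

\section{The Einstein-Maxwell-Born-Infeld System in Wave Coordinates}\label{S:Reduced}
In this section, we write \eqref{E:EMBI} as a symmetric hyperbolic system whose only singular term is the source in the Einstein equations. We use the standard local theory of such systems \cite{Ma} without further comment.
\sep

\subsection{The electromagnetic equations}
Let $N$, $S$, and $\gamma$ be the lapse, the shift, and the induced metric of the level sets of $t$. Norms, products, $\dv$, and $\curl$ refer to $\gamma$. We recall the Hamiltonian form of the theory \cite{BB,Br}. The fields $D$ and $B$ may take arbitrary values. With
\[
(\tau,v,d,b)\eqdef h^{-1}(1,\,D\times B,\,D,\,B),
\]
the electric and magnetic fields are $E=d-v\times B$ and $H=b+v\times D$. The map $(D,B)\mapsto(\tau,v,d,b)$ is a diffeomorphism onto the \emph{Born-Infeld manifold}
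\begin{equation}\label{E:Manifold}
\tau>0,\qquad \tau^2+|v|^2+|d|^2+|b|^2=1,\qquad \tau v=d\times b .
\end{equation}
Set $V\eqdef Nv-S$ and $L\eqdef\partial_t+V^i\partial_i$. The vectorfield $L$ is timelike, and
\begin{equation}\label{E:T}
T^{\lambda\nu}=g^{\lambda\nu}+\tau^{-1}\big(N^{-2}L^\lambda L^\nu-d^\lambda d^\nu-b^\lambda b^\nu-\tau^2\gamma^{\lambda\nu}\big).
\end{equation}
Taking the trace and using \eqref{E:Manifold}, we find that solutions of \eqref{E:EMBI} satisfy
\begin{equation}\label{E:R}
R+4\varkappa=2\varkappa\big\{(1-|v|^2)\tau^{-1}+\tau\big\}.
\end{equation}
Insert the formulas for $E$ and $H$ into the laws of Faraday and Amp\`ere. The electromagnetic equations then consist of $\dv D=\dv B=0$ and
\begin{equation}\label{E:Maxwell}
(\partial_t+\mathcal{L}_V)(\sqrt\gamma B)=-\sqrt\gamma\curl(Nd),\qquad
(\partial_t+\mathcal{L}_V)(\sqrt\gamma D)=\sqrt\gamma\curl(Nb),
\end{equation}
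where $\mathcal{L}_V$ is the Lie derivative of vector densities. Equations \eqref{E:Maxwell} transport the densities $\sqrt\gamma\dv B$ and $\sqrt\gamma\dv D$ along $L$.

The next lemma is a curved version of facts from \cite{Br,BY,Se}.

\begin{lemma}\label{L:Augmented}\textbf{(The augmented equations)}
There are functions $q,q',q^i$, linear in $\partial g$, smooth in $g$, and polynomial in $(\tau,v,d,b)$, such that solutions of the electromagnetic equations satisfy
\begin{subequations}\label{E:Aug}
\begin{align}
L\tau-\tau\partial_iV^i&=q'\tau,\label{E:Augtau}\\
Lv^i-N\big(b^j\partial_jb^i+d^j\partial_jd^i+\tau\gamma^{ij}\partial_j\tau\big)&=q^i,\label{E:Augv}\\
Lb^i-b^j\partial_jV^i+\tau\curl(Nd)^i&=qb^i,\label{E: Augb}\\
Ld^i-d^j\partial_jV^i-\tau\curl(Nb)^i&=qd^i.\label{E:Augd}
\end{align}
\end{subequations}
For given $g$, the matrix $\mathrm{diag}(1,\gamma,\gamma,\gamma)$ symmetrizes \eqref{E:Aug}. The system \eqref{E:Maxwell} is also symmetrizable. On \eqref{E:Manifold}, neither system has a speed greater than that of light.
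\end{lemma}

\begin{proof}
By \eqref{E:T}, the $\nu=0$ component of $\nabla_\lambda T^{\lambda\nu}=0$ has the form $\partial_\lambda(\sqrt\gamma hL^\lambda)=-q\sqrt\gamma h$. This gives \eqref{E:Augtau}. Together with \eqref{E:Maxwell}, it also gives the last two equations. The spatial components of $\nabla_\lambda T^{\lambda\nu}=0$ and the divergence constraints give \eqref{E:Augv}. The symmetry of the principal part is evident.

For the remaining claims, we may freeze the metric and take $g=m$. Without the divergence constraints, \eqref{E:Maxwell} is the system with electric current $v\dv D$ and magnetic current $v\dv B$. These currents do no work, since $E\cdot v=H\cdot v=0$. They add
\[
-(E+v\times B)\dv D-(H-v\times D)\dv B=-d\dv D-b\dv B
\]
to the right-hand side of the momentum balance, which cancels the same terms in $\partial_jT^{ij}$. Thus \eqref{E:Maxwell} implies \eqref{E:Aug} even without the constraints. The differential $\mathsf{E}$ of $(D,B)\mapsto(\tau,v,d,b)$ therefore intertwines the two symbols, and $\mathsf{E}^T\mathsf{E}$ symmetrizes \eqref{E:Maxwell}.

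The speeds of \eqref{E:Aug} in a unit direction $\zeta$ are $v\cdot\zeta$ and
\[
v\cdot\zeta\pm\big(\tau^2+(d\cdot\zeta)^2+(b\cdot\zeta)^2\big)^{1/2}.
\]
If $v=0$, they lie in $[-1,1]$. Otherwise, let $c=|v\cdot\zeta|/|v|$, and let $\varsigma$ be the largest eigenvalue of $d\otimes d+b\otimes b$. By \eqref{E:Manifold}, $(\varsigma+|v|^2)(\varsigma+\tau^2)=\varsigma$. The convex quadratic $(1-|v|c)^2-\tau^2-\varsigma(1-c^2)$ in $c$ thus has zero discriminant, and it is nonnegative. Since $d,b\perp v$, the speeds again lie in $[-1,1]$.
\end{proof}

\subsection{Summary of the reduced system}
In wave coordinates, by \eqref{E:T}, the Einstein equations read $g^{\lambda\nu}\partial_\lambda\partial_\nu g=\tau^{-1}\Theta$, where $\Theta$ is smooth in $(g,\partial g,\tau,v,d,b,\varkappa)$. Following \cite{FM}, we introduce unknowns $k_\lambda$ that stand for $\partial_\lambda g$, and we impose
\begin{equation}\label{E:Gravity}
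\begin{gathered}
-g^{00}\partial_tk_0-2g^{0i}\partial_ik_0-g^{ij}\partial_ik_j=-\tau^{-1}\Theta,\qquad g^{ij}(\partial_tk_j-\partial_jk_0)=0,\\
Lg=L^\lambda k_\lambda .
\end{gathered}
\end{equation}
The \emph{reduced system} consists of \eqref{E:Aug} and \eqref{E:Gravity}, with $\partial g$ replaced by $k$ in \eqref{E:Aug} and in $\Theta$. We do not impose \eqref{E:Manifold}, apart from $\tau>0$. Set $w\eqdef(g,\tau,v,d,b)$ and $u\eqdef(w,k)$. For $g$ near $m$, the reduced system has the form
\begin{equation}\label{E:Reduced}
A^\lambda(w)\partial_\lambda u=F(u),\qquad A^\lambda=\mathrm{diag}(A_w^\lambda,A_k^\lambda),\qquad F=(F_w,\tau^{-1}F_k).
\end{equation}
The $A^\lambda$ are symmetric, $A^0>0$, and $A^\lambda,F_w,F_k$ are smooth across $\tau=0$. If $k_i=\partial_ig$ initially, then $k=\rd g$. Indeed, the second equation in \eqref{E:Gravity} keeps $k$ closed, and the third then shows that $k-\rd g$ is Lie transported by $L$.

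A solution of \eqref{E:Constraints} and a choice of initial lapse and shift determine reduced data in the usual way: $K$ determines $\partial_t\gamma$, and the wave coordinate condition determines $\partial_tg_{0\nu}$.

\begin{lemma}\label{L:Propagation}\textbf{(From the reduced system to the original system)}
Suppose that on an open subset $\Sigma$ of a time slice, the data of a smooth reduced solution arise in this way. Then the solution satisfies \eqref{E:Manifold}, $k=\rd g$, the wave coordinate condition, and \eqref{E:EMBI} in the future $g$-domain of dependence of $\Sigma$.
\end{lemma}

\begin{proof}
Couple \eqref{E:Gravity} to \eqref{E:Maxwell} instead of \eqref{E:Aug}. By Lemma \ref{L:Augmented}, this system has a local solution. The divergence constraints propagate, so $\nabla_\lambda T^{\lambda\nu}=0$. The wave coordinate condition then propagates by the standard argument (see \cite[Section 4.3]{Sp14}). We obtain a solution of \eqref{E:EMBI}, hence of \eqref{E:Reduced}, and by uniqueness it is the given one. Since no speed exceeds that of light, the argument can be restarted from any $g$-spacelike hypersurface up to which the conclusion holds. Such hypersurfaces sweep out the domain of dependence.
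\end{proof}

The same local theory and the construction of \cite{CBG} assign to each smooth data set a maximal globally hyperbolic development $\M$. Every globally hyperbolic development of an open subset of the data embeds in $\M$.

\section{The Background Solution and the Geometric Coordinates}\label{S:Geometric}
In this section, we describe a plane symmetric solution that blows up. We then record the structure of the reduced system in coordinates in which this solution is smooth.
\sep

\subsection{The background}
Fix a nonnegative $f\in C_c^\infty((0,2))$ with $f(1)=1$, $f''(1)<0$, and $f(z)<z$ for all positive $z\neq1$. Note that $f'(1)=1$ and $\max f<2$. Define scalar functions of $(t,\eta)$ by
\[
\bar v\pm\bar\tau=\tfrac12\pm\tfrac1{10}\big(1-f(t\pm\eta)\big),\qquad \bar b\mp\bar d=\sqrt{1-(\bar v\pm\bar\tau)^2}.
\]
They satisfy $\bar\tau_t=\bar v_\eta$, $\bar v_t=\bar\tau_\eta$, $\bar b_t=-\bar d_\eta$, and $\bar d_t=-\bar b_\eta$. Define $\bar\varphi$ by $\rd\bar\varphi=\bar v\,\rd t+\bar\tau\,\rd\eta$ and $\bar\varphi(0,0)=0$. We have $2/5\le\bar v\le3/5$ and
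\[
\bar\mu\eqdef\bar\varphi_\eta=\bar\tau=\tfrac1{20}\big(2-f(t+\eta)-f(t-\eta)\big).
\]
For $0\le t\le1$, this function is positive except at $(t,\eta)=(1,0)$. At that point,
\begin{equation}\label{E:Nondeg}
\bar\mu=0,\qquad \bar\mu_t=-\tfrac1{10},\qquad \bar\mu_{\eta\eta}>0,\qquad \bar v=\bar\varphi=\tfrac12 .
\end{equation}
For $t<1$, set $x^1=\bar\varphi(t,\eta)$. Then $g=m$, $\tau=\bar\tau$, $v=\bar v\partial_1$, $d=\bar d\partial_2$, $b=\bar b\partial_3$ is a solution $\bar u$ of \eqref{E:Reduced} with $\varkappa=0$, and it satisfies \eqref{E:Manifold}. We denote its initial fields by $\bar D$ and $\bar B$. They are divergence-free.

The background is constant for $|x^1|\ge1$. Until Section \ref{S:Main}, we work on $\mathbb{T}^3=(\mathbb{R}/20\mathbb{Z})^3$. Then $\eta$ ranges over a circle, and differences of values of $\eta$ or $x^1$ are measured on the corresponding circle.

\subsection{The equations in geometric coordinates}
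Consider a reduced solution with $k=\rd g$ and $0\le\varkappa\le1$. Define $\eta$ by $L\eta=0$, with $x^1=\bar\varphi(0,\eta)$ at $t=0$. As long as $\partial_1\eta>0$, we can write $x^1=\varphi(t,\eta,y)$. We set
\begin{gather*}
\mu\eqdef Z_1\varphi,\qquad \xi\eqdef\mu\,\rd\eta=\rd x^1-Z_a\varphi\,\rd x^a,\qquad \rho\eqdef\mu/\tau,\\
\mathsf b\eqdef b^i\partial_i\eta,\qquad \mathsf d\eqdef d^i\partial_i\eta,\qquad
X\eqdef(w,\mu,\xi_2,\xi_3,\rho,\mathsf b,\mathsf d),\qquad \Y\eqdef(X,k).
\end{gather*}
For the background, $\bar\rho=1$ and $\bar{\mathsf b}=\bar{\mathsf d}=0$. Thus $\bar\Y$ is smooth for all $(t,\eta)$.

To reach every point of the crease, we will also replace $t$ by a \emph{tilted} time $t-\psi(y)$, which we again call $t$. This does not change the functions $\eta$ and $\Y$. It replaces $A^0$ by $A^0-A^I\partial_I\psi$. We divide $L$ and $V$ by $1-V^I\partial_I\psi$, so that $Lt=1$ still holds.

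\begin{lemma}\label{L:Structure}\textbf{(Structure of the equations)}
There is a compact neighborhood $\mathfrak K$ of the range of $\bar\Y|_{0\le t\le1}$ such that if $\Y\in\mathfrak K$ and $\|\psi\|_{C^2}$ is small, then $\rho\approx1$ and
\begin{align}
\mathscr G(u,\varphi)\eqdef\mu A^aZ_au+\A Z_1u-\mu F(u)&=0,\qquad \A\eqdef A^1-(Z_a\varphi)A^a,\label{E:G}\\
L\varphi=Z_0\varphi+V^IZ_I\varphi&=V^1,\label{E:Eikonal}\\
Z_0X&=\mathsf f^iZ_iX+\mathsf f .\label{E:X}
\end{align}
The blocks of $\A$ satisfy
\begin{equation}\label{E:Blocks}
\A_w=\mu\mathcal B,\qquad (A_k^0)^{-1}\A_k=\sum_{p=1}^3\Lambda_p\Pi_p,\qquad |\Lambda_p|\ge\tfrac14,
\end{equation}
where the $\Lambda_p$ are real and the $\Pi_p$ are complementary projections. Here $A^\lambda$ and $V$ are smooth functions of $(w,\rd\psi)$, and $\mathsf f^i,\mathsf f,\mathcal B,\Lambda_p,\Pi_p$ are smooth functions of $(\Y,\rd\psi)$.
\end{lemma}

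\begin{proof}
First let $\psi=0$. The identity $\partial_\lambda=\delta^a_\lambda Z_a+\mu^{-1}\xi_\lambda Z_1$ gives \eqref{E:G}, and $L\eta=0$ gives \eqref{E:Eikonal}. In the equations for $w$, derivatives occur only through the vectorfields
\begin{gather*}
L=Z_0+V^IZ_I,\qquad \tau\partial_i=\tau\delta_i^IZ_I+\rho^{-1}\xi_iZ_1,\\
b^i\partial_i=b^IZ_I+\mathsf bZ_1,\qquad d^i\partial_i=d^IZ_I+\mathsf dZ_1 .
\end{gather*}
This proves $\A_w=\mu\mathcal B$ and the $w$ components of \eqref{E:X}. Differentiating \eqref{E:Eikonal}, we find
\[
L\mu=\xi_iZ_1V^i,\qquad L\xi_I=-\xi_iZ_IV^i .
\]
In particular, $\partial_iV^i=\mu^{-1}L\mu+Z_IV^I$, so \eqref{E:Augtau} yields $L\rho=-\rho(Z_IV^I+q')$. Since $L\eta=0$, the equation for $b$ in \eqref{E:Aug} yields
\[
L\mathsf b=q\mathsf b-\rho^{-1}\xi_i\curl(Nd)^i .
\]
The $Z_1$ derivatives drop out of $\xi_i\curl(Nd)^i$ by antisymmetry. The same argument applies to $\mathsf d$, and \eqref{E:X} follows.

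Up to a nonvanishing factor, $\det(A_k^\lambda\zeta_\lambda)$ is a power of $\zeta_0^2\,g^{\lambda\nu}\zeta_\lambda\zeta_\nu$. On the background, the eigenvalues of $(A^0_k)^{-1}\A_k$ are therefore $-\bar v$ and $\pm1-\bar v$. For nearby states they remain three distinct roots of constant multiplicity. The matrix is symmetric with respect to $A_k^0$, so \eqref{E:Blocks} holds.

A small tilt does not affect this reasoning. It does not change $\A=A^\lambda\xi_\lambda$, and it multiplies $Z_0X$ in \eqref{E:X} by a matrix close to the identity.
\end{proof}

\section{Degenerate Energy Estimates}\label{S:Energy}
In this section, we show that at high order a spatial derivative costs at most a factor $\sigma^{-4/5}$, where $\sigma$ is the remaining time. This is the main estimate of the article.
\sep

\subsection{Assumptions}\label{SS:Assumptions}
We work in the setting of Lemma \ref{L:Structure}. The solution is smooth, with $\mu>0$, on a possibly tilted slab $t_1\le t\le T$, where $T-t_1\le1$. We set $\sigma\eqdef T-t$, and we assume that
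\begin{align}
\|\Y\|_{C^2}&\le M_0,\qquad \mu\ge c_0\big(\sigma+|\eta-\eta_*(y)|^2\big),\label{E:H1}\\
\|\Y\|_{C^J}&\le M,\label{E:H2}
\end{align}
for some function $\eta_*$. The integer $J\ge100$ will be chosen in terms of $M_0$ and $c_0$. We let $\mathring M_l$ be a bound for $\|\psi\|_{C^{l+2}}$ and for all $Z^\alpha\Y$ with $|\alpha|\le l$ at $t=t_1$.

Constants $C_0$ depend only on $M_0$ and $c_0$. Constants $C$ may also depend on the order of differentiation, on $M$, and on the $\mathring M_l$. \textbf{No constant depends on $T-t_1$ or on $\min\mu$.}

\begin{lemma}\label{L:mu}\textbf{(Consequences of the positivity of $\mu$)}
We have
\begin{equation}\label{E:mu}
|Z_i\mu|+|Z_i\tau|\le C_0\mu^{1/2}\quad(i=1,2,3),\qquad -Z_0\mu\le(\sigma^{-1}+C_0)\mu .
\end{equation}
\end{lemma}

\begin{proof}
A nonnegative function on $\mathbb{R}$ with $|\phi''|\le M_0$ satisfies $(\phi')^2\le2M_0\phi$. Together with $\tau=\mu/\rho$, this gives the first bound. For the second, use $0\le\mu|_{t=T}\le\mu+\sigma Z_0\mu+M_0\sigma^2/2$ and $\sigma\le\mu/c_0$.
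\end{proof}

\subsection{The estimates}
Let $\I\eqdef\mathrm{diag}(1,\sigma)$ be the matrix that multiplies the $k$ components by $\sigma$.

\begin{proposition}\label{P:Energy}\textbf{(Anisotropic estimates at all orders)}
Suppose that $J$ is sufficiently large in terms of $M_0$ and $c_0$. Then for $|\alpha|=n\ge10$,
\begin{equation}\label{E:High}
\sigma^{[\alpha]}\big(\|\mu^{1/2}\I Z^\alpha u\|+\|\mu^{-1/2}Z^\alpha\varphi\|\big)\le C(n,M,\mathring M_n)\,\sigma^6 .
\end{equation}
Moreover, for every $\beta$,
\begin{equation}\label{E:HighPointwise}
|Z^\beta\Y|\le C(\beta,M,\mathring M_{|\beta|+3})\,\sigma^{-1-[\beta]} .
\end{equation}
\end{proposition}

\begin{proof}
For $10\le n\le J$, \eqref{E:High} follows from \eqref{E:H1}--\eqref{E:H2}. Let $n>J$, and assume \eqref{E:High} at the orders $10,\dots,n-1$.

\medskip\noindent\textbf{Step 1: The good unknowns.}
For $|\alpha|=n$, set
\[
\chi_\alpha\eqdef\mu^{-1}Z^\alpha\varphi,\qquad U_\alpha\eqdef Z^\alpha u-\chi_\alpha Z_1u,
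\]
\[
\E_\alpha^2\eqdef\sigma^{2[\alpha]}\int\mu\big\{\langle A^0\I U_\alpha,\I U_\alpha\rangle+n\chi_\alpha^2\big\}\,\rd\eta\,\rd y,\qquad \E^2\eqdef\sum_{|\alpha|=n}\E_\alpha^2 .
\]
It suffices to prove $\E\le C\sigma^6$. Let $\mathscr G'$ be the linearization of $\mathscr G$ in $(u,\varphi)$. Since $\mathscr G$ is a density under reparametrizations of $\eta$, every function $\chi$ satisfies $\mathscr G'[\chi Z_1u,\chi Z_1\varphi]=Z_1(\chi\mathscr G)=0$. Hence
\[
\mathscr G'[Z^\alpha u,Z^\alpha\varphi]=\mathscr G'[U_\alpha,0]=\mu A^aZ_aU_\alpha+\A Z_1U_\alpha+\mathcal CU_\alpha .
\]
By \eqref{E:Reduced}, the blocks of the matrix $\mathcal C$ satisfy $|\mathcal C_{ww}|+|\mathcal C_{kk}|\le C_0$, $|\mathcal C_{wk}|\le C_0\mu$, and $|\mathcal C_{kw}|\le C_0\mu^{-1}$. Since $\mu\ge c_0\sigma$,
\begin{equation}\label{E:C}
|\I\mathcal CU|\le C_0\,\mu\sigma^{-1}|\I U| .
\end{equation}

\medskip\noindent\textbf{Step 2: Harmless terms.}
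Fix $\alpha$ with $|\alpha|=n$. We call a term $\mathsf R$ \emph{harmless} if
\[
\sigma^{[\alpha]}\|\mu^{-1/2}\I\mathsf R\|\le C\big(\sigma^{-4/5}\E+\sigma^5\big).
\]
In the equation for $\chi_\alpha$, the factor $\I$ is omitted.

For $|\beta|\ge1$, let $\ff_\beta$ stand for any of $Z^\beta u$, $Z^\beta\tau/\tau$, and $Z^\beta\mu/\mu$. We call a factor \emph{low} if $|\beta|\le J$, and \emph{high} otherwise. A low $\ff_\beta$ is $O(\sigma^{-1})$, and by \eqref{E:mu} it is $O(\sigma^{-1/2})$ when $\beta=1_i$. For high factors we use the induction hypothesis and the embedding $H^2\subset L^\infty$. We obtain
\begin{align}
|\ff_\beta|&\le C\sigma^{|\beta|/20-[\beta]},&&1\le|\beta|\le J,\label{E:Low}\\
|\ff_\beta|+|Z^\beta\varphi|&\le C\sigma^{2-[\beta]},&&J<|\beta|\le n-4 .\label{E:Mid}
\end{align}
We claim that terms of the following three types are harmless.

\smallskip
\emph{Type 1.} These are the terms $\mathsf cZ^\beta u$ and $\mathsf c\chi_\beta$ with $|\beta|=n$, where $\mathsf c$ is block diagonal in the first case, and where either
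\[
|\mathsf c|\le C\mu^{1/2}\ \text{ and }\ \beta_0\le\alpha_0+1,\qquad\text{or}\qquad |\mathsf c|\le C\ \text{ and }\ \beta_0\le\alpha_0-1 .
\]
Since $[\alpha]-[\beta]=(\alpha_0-\beta_0)/4$, both alternatives give the bound $C\sigma^{-3/4}\E$.

\smallskip
\emph{Type 2.} These are products of a bounded function and factors $Z^\beta u$, $Z^\beta\varphi$, where
\[
1\le|\beta|\le n-1,\qquad \textstyle\sum|\beta|\le n+2,\qquad \sum\beta_0\le\alpha_0+1,
\]
and where factors $Z^\beta k$ occur only in the $k$ components. It suffices to show that $\sigma^{[\alpha]}\|\mu^{1/2}\I\mathsf R\|\le C\sigma^6$. The low factors are bounded, so this is clear if there is no high factor. If there is exactly one, then $[\beta]\le[\alpha]-\frac45+\frac14\le[\alpha]$, and we use \eqref{E:High}. If there are several, then we use \eqref{E:High} for one of them and \eqref{E:Mid} for the rest, noting that $\sum[\beta]\le[\alpha]+2$.

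\smallskip
\emph{Type 3.} These are bounded multiples of $\mu\prod\ff_\beta$ in the $w$ components, and of $\mu\tau^{-1}\prod\ff_\beta$ in the $k$ components, where
\[
1\le|\beta|\le n-1,\qquad \textstyle\sum\beta\le\alpha,\qquad \sum|\beta|\ge n-1 .
\]
Since $\sigma/\tau\le C_0$, we must bound $\sigma^{[\alpha]}\|\mu^{1/2}\prod\ff_\beta\|$. If all factors are low, then \eqref{E:Low} gives $C\sigma^{(n-1)/20}\le C\sigma^5$. Otherwise we put a factor of highest order in $L^2$ and bound the others by $C\sigma^{-[\beta]}$. By \eqref{E:High}, the highest factor satisfies $\sigma^{[\beta]}\|\mu^{1/2}\ff_\beta\|\le C\sigma^5$, with one exception. The exception is $Z^\beta\mu/\mu=\chi_{\beta+1_1}$ with $|\beta|=n-1$, for which the bound is $C\sigma^{-4/5}\E$.

\medskip\noindent\textbf{Step 3: The commuted equations.}
We apply $Z^\alpha$ to \eqref{E:G}. The terms in $Z^\alpha(\mu F)$ that are not part of $\mathscr G'$ are of Type 3. Up to these and to terms of Type 2, $-\mathscr G'[U_\alpha,0]$ equals
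\begin{equation}\label{E:Sub}
\begin{split}
\sum_\lambda\alpha_\lambda\Big\{&Z_\lambda(\mu A^a)\,Z^{\alpha-1_\lambda}Z_au+(Z_\lambda\A)\,Z^{\alpha-1_\lambda}Z_1u\\
&+Z_\lambda(A^aZ_au)\,Z^{\alpha-1_\lambda}Z_1\varphi-Z_\lambda(A^aZ_1u)\,Z^{\alpha-1_\lambda}Z_a\varphi\Big\}.
\end{split}
\end{equation}
The second line is of Type 1, because $Z^\beta\varphi=\mu\chi_\beta$. By \eqref{E:mu}, the first term is of Type 1 except for the part $\alpha_0(Z_0\mu)A^0Z^\alpha u$. The $w$ components of the second term are of Type 1, because $\A_w=\mu\mathcal B$.

For the $k$ components of the second term, we apply $Z^{\alpha-1_\lambda}$ to the $k$ components of \eqref{E:G} and invert $\A_k$. This expresses $Z^{\alpha-1_\lambda}Z_1k$ through bounded multiples of $\mu Z^{\alpha-1_\lambda}Z_ak$ and $Z^{\alpha-1_\lambda}Z_\nu\varphi$, which are of Type 1, and through terms of Types 2 and 3. We conclude that
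\begin{equation}\label{E:U}
\mu A^aZ_aU_\alpha+\A Z_1U_\alpha+\mathcal CU_\alpha=-\alpha_0(Z_0\mu)A^0(U_\alpha+\chi_\alpha Z_1u)+\text{harmless}.
\end{equation}

Next, set $\Upsilon\eqdef\partial_wV^1-(Z_I\varphi)\partial_wV^I$. From \eqref{E:Eikonal} we obtain $L\mu=\Upsilon\cdot Z_1w$ and, up to terms of Type 2,
\[
LZ^\alpha\varphi=\Upsilon\cdot Z^\alpha w-\sum_\lambda\alpha_\lambda(Z_\lambda V^I)Z^{\alpha-1_\lambda}Z_I\varphi .
\]
The last sum is of Type 1. Therefore
\begin{equation}\label{E:chi}
\mu L\chi_\alpha=\Upsilon\cdot(U_\alpha)_w+\text{harmless}.
\end{equation}

\medskip\noindent\textbf{Step 4: The energy inequality.}
We pair \eqref{E:U} with $\I^2U_\alpha$ and \eqref{E:chi} with $n\chi_\alpha$, multiply by $\sigma^{2[\alpha]}$, and integrate by parts. Apart from harmless terms, the contributions to $\frac12\frac{d}{dt}\E_\alpha^2$ are as follows.
\begin{itemize}
\item The derivative of $\sigma^{2[\alpha]}$ gives $-[\alpha]\sigma^{-1}\E_\alpha^2$. The derivative of $\I$ gives a nonpositive term.
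\item The derivatives of $\mu A^a$, $\A$, $\mu$, and $\mu V^I$ are at most $C_0\le C_0\mu/\sigma$. Together with \eqref{E:C}, they give at most $C_0\sigma^{-1}\E_\alpha^2$.
\item By \eqref{E:mu}, the term $-\alpha_0(Z_0\mu)A^0U_\alpha$ gives at most $\alpha_0(\sigma^{-1}+C_0)\E_\alpha^2$.
\item The two terms that couple $U_\alpha$ to $\chi_\alpha$ are bounded pointwise by
\[
C_0n|\I U_\alpha||\chi_\alpha|\le C_0\sqrt n\,\big(|\I U_\alpha|^2+n\chi_\alpha^2\big).
\]
They give at most $C_0\sqrt n\,\sigma^{-1}\E_\alpha^2$.
\end{itemize}
Since $[\alpha]-\alpha_0\ge n/20$, we arrive at
\[
\frac{d\E}{dt}\le-\Big(\frac n{20}-C_0\sqrt n\Big)\frac{\E}{\sigma}+C\sigma^{-4/5}\E+C\sigma^5 .
\]
We now fix $J$ so that $n/20-C_0\sqrt n\ge7$ for all $n>J$. Then
\[
\frac{d}{dt}(\sigma^{-7}\E)\le C\sigma^{-4/5}(\sigma^{-7}\E)+C\sigma^{-2}.
\]
At $t=t_1$ we have $\E\le C\sigma^{4n/5-1/2}\le C\sigma^7$. Gronwall's lemma gives $\E\le C\sigma^6$, which closes the induction.

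It follows that \eqref{E:Mid} holds for all $|\beta|>J$. Each component of $\Y$ is a smooth function of $(u,Z\varphi,y)$, possibly divided by $\mu$ or $\tau$. Thus \eqref{E:HighPointwise} follows from \eqref{E:Low}, \eqref{E:Mid}, and the chain rule.
\end{proof}

\section{Nondegenerate Pointwise Estimates}\label{S:Pointwise}
In this section, we use Proposition \ref{P:Energy} to bound every derivative of $\Y$ uniformly up to $t=T$.
\sep

\begin{proposition}\label{P:Pointwise}\textbf{(Uniform bounds)}
Under the assumptions of Section \ref{SS:Assumptions}, there is a constant $C_1\ge1$, depending only on $\mathfrak K$, such that
\begin{equation}\label{E:Improved}
\|\Y\|_{C^J}\le C_1\mathring M_J+C(M,\mathring M_{21J+3})\,(T-t_1)^{1/10}.
\end{equation}
Moreover, $\|\Y\|_{C^l}\le C(l,M,\mathring M_{21l+3})$ for every $l>J$.
\end{proposition}

\begin{proof}
Set $Y_l(t)\eqdef\max_{|\alpha|\le l}\|Z^\alpha\Y(t)\|_{L^\infty}$. Let $l\ge J$, and suppose that $Y_{l-1}$ has been bounded. For $l=J$, this follows from \eqref{E:H2}. Let $|\alpha|\le l$ and $r=20l$. The Landau-Kolmogorov inequality and \eqref{E:HighPointwise} give
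\begin{equation}\label{E:Interp}
\|Z_iZ^\alpha\Y\|_{L^\infty}\le C\|Z^\alpha\Y\|_{L^\infty}^{1-1/r}\|Z_i^rZ^\alpha\Y\|_{L^\infty}^{1/r}\le C\sigma^{-9/10}(1+Y_l),
\end{equation}
because $1+\frac{21}{20}l+\frac45r\le\frac9{10}r$.

We apply $Z^\alpha$ to \eqref{E:X}. The only terms of order $l+1$ are $\mathsf f^iZ_iZ^\alpha X$, and the remaining terms are at most linear in the derivatives of order $l$. Hence
\begin{equation}\label{E:Xest}
|Z_0Z^\alpha X|\le C\sigma^{-9/10}(1+Y_l).
\end{equation}
The $k$ components of \eqref{E:G} are $\mu A^a_kZ_ak+\A_kZ_1k=\rho F_k$. All coefficients here are smooth in $\Y$. We apply $Z^\alpha$ first, and only then multiply by $\Pi_p(A_k^0)^{-1}$. Using \eqref{E:Interp} for the terms $\mu A_k^IZ_IZ^\alpha k$, we find
\begin{equation}\label{E:kest}
\big|(Z_0+\mu^{-1}\Lambda_pZ_1)(\Pi_pZ^\alpha k)\big|\le C\big(\mu^{-1}+\sigma^{-9/10}\big)(1+Y_l).
\end{equation}

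Consider an integral curve of $Z_0+\mu^{-1}\Lambda_pZ_1$ over a time interval $[t',t'']$. Along it, $y$ is constant and $\eta$ is monotone. Let $\Delta$ be the distance traveled in $\eta$. By \eqref{E:H1},
\[
t''-t'\ge C^{-1}\int|\eta-\eta_*|^2\,|\rd\eta|\ge C^{-1}\min(\Delta^3,\Delta).
\]
Consequently, $\int\mu^{-1}\rd t\le4\Delta\le C(t''-t')^{1/3}$. Integrating \eqref{E:Xest} and \eqref{E:kest}, we obtain
\[
\sup_{[t',t'']}Y_l\le C_1Y_l(t')+C(t''-t')^{1/10}\Big(1+\sup_{[t',t'']}Y_l\Big).
\]
For $l=J$, this and \eqref{E:H2} give \eqref{E:Improved}. For $l>J$, we split $[t_1,T]$ into a bounded number of intervals on which the last term can be absorbed. This bounds $Y_l$, and the proposition follows by induction.
\end{proof}

\section{Existence up to the Crease}\label{S:Crease}
In this section, we close a bootstrap argument for the reduced system on $\mathbb{T}^3$. No constraints are needed other than $k=\rd g$.
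\sep

\begin{theorem}\label{T:Crease}\textbf{(Stable blowup for the reduced system)}
There are an integer $\ell_0$ and an $\varepsilon>0$ with the following property. Let $0\le\varkappa\le\varepsilon$, and consider smooth data for \eqref{E:Reduced} on $\mathbb{T}^3$ with $k_i=\partial_ig$ and $\|u-\bar u\|_{C^{\ell_0}}\le\varepsilon$. Then there are smooth functions $\ft(y)$ and $\fe(y)$ such that the solution exists for $0\le t<\ft(y)$. In geometric coordinates, $\Y$ extends smoothly to $0\le t\le\ft(y)$, and
\begin{equation}\label{E:Rate}
\tau\approx\mu\approx\ft(y)-t+|\eta-\fe(y)|^2 .
\end{equation}
By decreasing $\varepsilon$, one can make $\|\ft-1\|_{C^2}$, $\|\fe\|_{C^0}$, and $\|\Y-\bar\Y\|_{C^2}$ as small as desired.
\end{theorem}

\begin{proof}
\textbf{Step 1: The constants.}
By \eqref{E:Nondeg}, there are $\eta_0,c_1>0$ such that at $t=1$ the background satisfies
\begin{equation}\label{E:Shape}
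Z_0\mu<-c_1\ \text{ and }\ Z_1^2\mu>c_1\quad\text{for }|\eta|\le\eta_0,\qquad \mu>c_1\quad\text{for }|\eta|\ge\eta_0 .
\end{equation}
If \eqref{E:Shape} and $\mu>0$ hold on a tilted slab, then the lower bound in \eqref{E:H1} holds there, with $c_0$ determined by $c_1$. Indeed, one takes $\eta_*(y)$ to be the minimum point of $\mu$ over $|\eta|\le\eta_0$ on the top of the slab.

Let $\bar M_l\eqdef2(\|\bar\Y\|_{C^l(0\le t\le1)}+1)$ and $M_0\eqdef\bar M_2$. This fixes $J$. We set $J'\eqdef21J+3$, $\ell_0\eqdef J'+10$, and $M_*\eqdef4(C_1\bar M_J+1)$. Let $\delta>0$ be small in terms of these constants. By Cauchy stability, if $\varepsilon$ is small, then the solution exists for $0\le t\le1-\delta^2$, and there
\begin{equation}\label{E:Cauchy}
\|\Y-\bar\Y\|_{C^{J'}}\le\delta^3 .
\end{equation}

\medskip\noindent\textbf{Step 2: The bootstrap regions.}
Let $\mu_\star(t,y)\eqdef\min_\eta\mu$ and $\theta_0\eqdef\delta^2/5$. We call $\theta\in(0,\theta_0]$ \emph{admissible} if there is a smooth function $\ft_\theta$ with $|\ft_\theta-1|\le\delta$ such that on $\Omega_\theta\eqdef\{0\le t\le\ft_\theta(y)\}$ the solution is smooth, $\mu>0$, and
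\[
\|\Y\|_{C^J(\Omega_\theta)}\le M_*,\qquad \mu_\star(\ft_\theta(y),y)=\theta .
\]
By \eqref{E:Nondeg} and \eqref{E:Cauchy}, $\theta_0$ is admissible, with $\ft_{\theta_0}=1-2\delta^2+O(\delta^3)$.

Let $\theta$ be admissible. For $t\ge1-2\delta$, the derivatives of $\Y$ of order at most $2$ are within $O(\delta)$ of those of $\bar\Y$ at $t=1$. Hence $\Y\in\mathfrak K$ and \eqref{E:Shape} hold there. The minimum $\mu_\star$ is attained at a unique, nondegenerate point, so $\mu_\star$ is smooth and $Z_0\mu_\star<-c_1$. It follows that $|\ft_\theta-1|\le C\delta^2$.

The background does not depend on $y$. By \eqref{E:Cauchy} and the bound on $\ft_\theta$, we therefore have $|Z_I\mu|+|Z_\lambda Z_I\mu|\le C\delta^2$ on $\Omega_\theta$. Implicit differentiation now gives
\begin{equation}\label{E:ttheta}
\|\ft_\theta-1\|_{C^2}\le C\delta^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: Improving the bound.}
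Fix $y_0$. By \eqref{E:ttheta}, there is a trigonometric polynomial $\psi$ of degree one, with coefficients $O(\delta^2)$, such that $\psi(y_0)=0$ and $\psi\le\ft_\theta-\ft_\theta(y_0)$. One matches the gradient at $y_0$ with sine terms and subtracts a multiple of $\sum_I\big(1-\cos\frac{\pi}{10}(y^I-y_0^I)\big)$. The tilted slab
\[
1-\delta\le t-\psi(y)\le\ft_\theta(y_0)
\]
lies in $\Omega_\theta\cap\{t\ge1-2\delta\}$, and its lower boundary lies in $\{t\le1-\delta/2\}$.

The tilt changes norms of order at most $J'$ by less than a factor of $2$. Thus the assumptions of Section \ref{SS:Assumptions} hold on the slab, with $M=2M_*$ and with $\mathring M_l=\bar M_l$ for $l\le J'$. For $l>J'$, we can choose $\mathring M_l$ independently of $\theta$ and $y_0$, since the solution is smooth for $t\le1-\delta/2$.

For small $\delta$, the right-hand side of \eqref{E:Improved} is at most $M_*/4$. The slab contains all points of $\Omega_\theta$ with $y=y_0$ and $t\ge1-\delta$, and $y_0$ is arbitrary. Hence $\|\Y\|_{C^J(\Omega_\theta)}\le M_*/2$. By Proposition \ref{P:Pointwise}, every norm $\|\Y\|_{C^l(\Omega_\theta)}$ is also bounded independently of $\theta$.

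\medskip\noindent\textbf{Step 4: Conclusion.}
These uniform bounds show that the set of admissible $\theta$ is closed in $(0,\theta_0]$. It is also open. Indeed, the top of $\Omega_\theta$ is spacelike for \eqref{E:Reduced}, and $\mu,\tau>0$ on it, so the solution and $\eta$ extend beyond it. Thus every $\theta\in(0,\theta_0]$ is admissible.

As $\theta\downarrow0$, the $\ft_\theta$ increase to a function $\ft$, with convergence in $C^\infty$. The array $\Y$ extends smoothly to $t=\ft(y)$, where $\mu_\star=0$. Let $\fe(y)$ be the minimum point there. Then \eqref{E:Rate} follows from \eqref{E:Shape}, and the last claim follows by taking $\delta$ small.
\end{proof}

The \emph{crease} is the surface $\mathscr C\eqdef\{t=\ft(y),\ \eta=\fe(y)\}$. Its image in the coordinates $(t,x)$ is a smooth graph over $y$ with small slope, so it is spacelike. We set
\begin{equation}\label{E:sz}
s\eqdef t-\ft(y),\qquad \fx(t,y)\eqdef\varphi(t,\fe(y),y),\qquad z\eqdef x^1-\fx(t,y).
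\end{equation}
Integrating \eqref{E:Rate} in $\eta$, we obtain $|z|\approx|s||\eta-\fe|+|\eta-\fe|^3$. Hence
\begin{equation}\label{E:RateCartesian}
\tau\approx|s|+|z|^{2/3}\qquad(s\le0).
\end{equation}
Similarly, $|\varphi(t,\eta,y)-\varphi(t,\eta',y)|\ge C^{-1}|\eta-\eta'|^3$. Thus $\eta$, and with it $k=\rd g$, is $C^{1/3}$ in $(t,x)$ on $\{s\le0\}$.

\section{Continuation Past the Crease}\label{S:Beyond}
In this section, we extend the reduced solution to the complement of a thin wedge. The wedge has timelike faces, so the constraints need not hold everywhere in the extension. We therefore also prove a lemma that restores them on one side of a hypersurface.
\sep

\subsection{The reduced solution outside of a wedge}
In geometric coordinates, extend $\varphi$, $\rho$, and all components of $u$ other than $\tau$ smoothly to small $s>0$. Define $\mu=Z_1\varphi$ and $\tau=\mu/\rho$ there, and extend $z$ by \eqref{E:sz}.

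\begin{proposition}\label{P:Wedge}\textbf{(Extension of the reduced solution)}
For some $s_1>0$, the solution from Theorem \ref{T:Crease} extends to a smooth solution of \eqref{E:Reduced}, with $\tau>0$ and $g$ uniformly close to $m$, on
\[
\widetilde\Omega\eqdef\{t\ge0,\ s<s_1\}\setminus\mathscr W,\qquad \mathscr W\eqdef\{s\ge0,\ |z|\le s/10\}.
\]
\end{proposition}

\begin{proof}
We use $s$ as the time coordinate. For $s>0$, we have
\[
C^{-1}|\eta-\fe|^2-Cs\le\mu\le C\big(|\eta-\fe|^2+s\big).
\]
Fix a small $c>0$. For small $s$, we have $\mu\ge C^{-1}s^{2/3}$ on the arc $|\eta-\fe|\ge cs^{1/3}$, and $|z|<s/30$ at its endpoints. The extended functions therefore define a smooth function $u^*$ of $(s,x)$ on $\{|z|\ge s/30\}$.

On this set, $\tau^*\ge C^{-1}s^{2/3}$ and $|\partial u^*|\le Cs^{-2/3}$. Every higher derivative of $u^*$ is bounded by a power of $1/s$. Because $\mu/\tau=\rho$, the expression $\mathscr G$ is smooth in geometric coordinates, and it vanishes for $s\le0$. Hence $F(u^*)-A^\lambda(w^*)\partial_\lambda u^*$ and all its derivatives are $O(s^\infty)$.

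Let $\vartheta=\vartheta(z/s)$ be a cutoff that equals $1$ for $|z|\ge s/10$ and $0$ for $|z|\le s/20$. Let $\hat w\eqdef\vartheta w^*+(1-\vartheta)w_\circ$, where $w_\circ$ is the background state at $(t,\eta)=(1,0)$. For an unknown $r=(r_w,r_k)$, write $u=(w,k)\eqdef u^*+(r_w,s^{-1}r_k)$. On all of $\mathbb{T}^3$, consider the system
\begin{equation}\label{E:Remainder}
\begin{split}
A^\lambda(\hat w+r_w)\partial_\lambda r={}&s^{-1}\big(0,A_k^0(\hat w+r_w)r_k\big)\\
&+\vartheta\,\mathrm{diag}(1,s)\big\{F(u)-A^\lambda(w)\partial_\lambda u^*\big\}.
\end{split}
\end{equation}
Where $\vartheta=1$, it says that $u$ solves \eqref{E:Reduced}.

If $|r|\le s^2$ and $s$ is small, then $\tau\ge\tau^*/2$ on the support of $\vartheta$. The first derivatives of the matrices in \eqref{E:Remainder} are $O(1/s)$. So is the $r$-derivative of the right-hand side, because $s\tau^{-2}+\tau^{-1}+|\partial u^*|\le C/s$. Lemma \ref{L:Fuchsian} provides a solution $r$ that is $O(s^\infty)$ together with all its derivatives. Away from the crease, $u$ then joins smoothly to the solution in $\{s\le0\}$.
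\end{proof}

\subsection{Solving the constraints on one side}
The next lemma uses solution operators with conic support, which we take from Mao and Tao \cite{MT}.

\begin{lemma}\label{L:OneSided}\textbf{(One-sided solution of the constraints)}
Let $(\gamma,K,D,B)$ be smooth near $0\in\mathbb{R}^3$. Let $\Q$ be a closed set and $\Gamma$ an open convex cone. Assume that $x'\in\Q$ whenever $x\in\Q$, $x'-x\in\Gamma$, and $x,x'$ are near $0$. If \eqref{E:Constraints} holds outside of $\Q$, then near $0$ there is a smooth solution of \eqref{E:Constraints} that agrees with the given fields outside of $\Q$.
\end{lemma}

\begin{proof}
After a linear change of coordinates, $\gamma(0)=\um$. Choose $\omega\in C_c^\infty(\Gamma\cap\mathbb{S}^2)$ with integral $1$, and set $\mathsf K^{ij}\eqdef\omega(x/|x|)x^ix^j|x|^{-3}$. Then $\partial_i\partial_j\mathsf K^{ij}$ is the Dirac mass. The formulas
\[
\partial_j\mathsf K^{ij}*\phi,\qquad \mathsf K^{ij}*\phi,\qquad \partial_l\mathsf K^{li}*\phi^j+\partial_l\mathsf K^{lj}*\phi^i-\partial_l\mathsf K^{ij}*\phi^l
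\]
therefore give right inverses of the divergence of vectorfields, the double divergence, and the divergence of symmetric tensors. By Calder\'on-Zygmund theory, they locally gain one, two, and one derivatives. Near $0$, they preserve the property of being supported in $\Q$.

Using the first operator and a cutoff, we make the densities $\sqrt\gamma D$ and $\sqrt\gamma B$ divergence-free near $0$. We keep these densities fixed from now on. Write the other two constraints as $\Phi(\gamma,K)=0$. Dilating by a small factor, we may assume that on $\{|x|\le3\}$, the pair $(\gamma,K)$ is close to $(\um,0)$ in $C^4$, the densities are bounded in $C^4$, and $\varkappa$ is small.

At $(\um,0)$ and $\varkappa=0$, the linearization of $\Phi$ is
\[
\big(\partial_i\partial_j(\dot\gamma_{ij}-\delta_{ij}\tr\dot\gamma),\ \partial_i(\dot K_{ij}-\delta_{ij}\tr\dot K)\big).
\]
The last two operators provide a right inverse $\mathsf S$ of it. Let $\vartheta$ be a cutoff supported in $\{|x|<2\}$ and equal to $1$ near $0$. The map
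\[
\phi\mapsto\vartheta\big\{\phi-\Phi\big((\gamma,K)+\mathsf S\phi\big)\big\}
\]
is a contraction on a small ball in the space of $H^2$ functions supported in $\Q\cap\{|x|\le2\}$. Its fixed point gives $\Phi=0$ near $0$. Since $\mathsf S$ commutes with translations, the difference quotients of $\phi$ and of its derivatives satisfy linear equations with an operator of the same small norm. By induction, $\phi$ is smooth.
\end{proof}

\section{Naked Singularities and Cosmic Censorship}\label{S:Main}
In this section, we prove our main results. Theorem \ref{T:Main} concerns all data that are close to the background in one ball. Theorem \ref{T:SCC} shows that such data can be asymptotically flat and have small mass.
\sep

\subsection{Statement of the theorems}

\begin{theorem}\label{T:Main}\textbf{(Stable formation of locally naked singularities)}
There are an integer $\ell$ and an $\varepsilon_0>0$ with the following property. Let $0<\varkappa\le\varepsilon_0$, and let $(\gamma,K,D,B)$ be any smooth solution of \eqref{E:Constraints} on $\mathbb{R}^3$ such that
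\begin{equation}\label{E:Open}
\big\|(\gamma,K,D,B)-(\um,0,\bar D,\bar B)\big\|_{C^\ell(|x|\le6)}<\varepsilon_0 .
\end{equation}
Then its maximal globally hyperbolic development $\M$ has the following properties.
\begin{enumerate}
\item[(i)] \textbf{Curvature blowup.} There are smooth functions $\ft(y)$ and $\fx(t,y)$, close to $1$ and $t/2$, such that $\M$ contains the wave coordinate region $\{|x|<3,\ 0\le t<\ft(y)\}$. In this region, $g$ is uniformly $C^{1,1/3}$, and
\begin{equation}\label{E:Blowup}
h\approx\frac{1}{\ft(y)-t+|x^1-\fx(t,y)|^{2/3}},\qquad R+4\varkappa\approx\varkappa h .
\end{equation}
\item[(ii)] \textbf{Extendibility.} $\M$ is a proper open subset of a connected spacetime $\M'$, to which $(g,\Far)$ extends as a smooth solution of \eqref{E:EMBI}.
\item[(iii)] \textbf{Visibility.} The chronological past of some point of $\M'$ contains a future-inextendible timelike geodesic of $\M$ that has finite length and along which $R\to\infty$.
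\end{enumerate}
If instead $\varkappa=0$ and $(\gamma,K)=(\um,0)$, then the MBI solution exists in a region as in (i) and satisfies the first estimate in \eqref{E:Blowup}.
\end{theorem}

\begin{theorem}\label{T:SCC}\textbf{(Failure of strong cosmic censorship)}
Let $\varkappa=1$. There are smooth, complete solutions of \eqref{E:Constraints} on $\mathbb{R}^3$, with $D$ and $B$ compactly supported, with
\[
\gamma=\Big(1+\frac{2M_{ADM}}{|x|}\Big)\um+O(|x|^{-2}),\qquad K=O(|x|^{-3}),
\]
and with $M_{ADM}>0$ arbitrarily small, that have the following property. All smooth solutions of \eqref{E:Constraints} in a $C^\ell_{loc}$ neighborhood of these data satisfy conclusions (ii) and (iii) of Theorem \ref{T:Main} and, after a rescaling, conclusion (i).
\end{theorem}

A $C^\ell_{loc}$ neighborhood is also a neighborhood in every weighted Sobolev topology of sufficiently high order. The data with inextendible developments are therefore not dense in any of these topologies.

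\subsection{Proof of Theorem \ref{T:Main}}

\noindent\textbf{Step 1: Localization.}
We form the reduced data with lapse $1$ and shift $0$. We cut off the difference between $(w,k_0)$ and the background in the shell $11/2<|x|<6$, and we set $k_i=\partial_ig$. This gives data on $\mathbb{T}^3$. If $\ell=\ell_0+1$ and $\varepsilon_0$ is small, then Theorem \ref{T:Crease} and Proposition \ref{P:Wedge} yield a reduced solution $u$ on $\widetilde\Omega$. We take $s_1$ small, and we extend $u$ to slightly negative times.

Let $\Sigma\eqdef\{t=0,\ |x|\le5\}$. In $(\widetilde\Omega,g)$, let $\M_0$ be the interior of the future domain of dependence of $\Sigma$, and let $\mathscr H$ be the future Cauchy horizon of $\Sigma$. By Lemma \ref{L:Propagation}, $u$ solves \eqref{E:EMBI} on $\M_0$. Hence there is an embedding $\iota:\M_0\to\M$ that preserves $g$ and $\Far$.

Since $g$ is close to $m$ and $s$ is a time function, $\M_0$ contains $\{|x|<3,\ 0<t<\ft(y)\}$. Part (i) now follows from \eqref{E:RateCartesian}, the remark after it, and \eqref{E:R}, because $|v|<2/3$. This argument also proves the claim for $\varkappa=0$.

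\medskip\noindent\textbf{Step 2: The horizon emanates from the crease.}
We use the following facts from \cite[Section 8.3]{Wa}. A point lies in the closure of the future domain of dependence if and only if every past-inextendible timelike curve from it meets $\Sigma$. The past of such a point, within $\{t>0\}$, lies in $\M_0$. The set $\mathscr H$ is achronal. Each of its points lies on a null geodesic in $\mathscr H$, called a generator, that is past-inextendible or ends on the edge of $\Sigma$.

The one-forms $\rd s$ and $\rd z$ are close to $\rd t$ and $\rd x^1-\frac12\rd t$. Thus $|\rd z/\rd s|<8/5$ along causal curves, and the faces $z=\pm s/10$ of $\mathscr W$ are timelike. From any point sufficiently close to a point of a face with $s>0$, a past-directed timelike curve runs into $\mathscr W$. Such points are not in $\overline{\M_0}$. On the other hand, the point $(s,z,y)=(s_1/2,s_1,0)$ lies in $\M_0$. Hence $\mathscr H$ meets
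\[
\mathscr N\eqdef\widetilde\Omega\cap\{s>0,\ |x|<2\}.
\]

Let $q\in\mathscr H\cap\mathscr N$, and follow a generator from $q$ to the past. It cannot enter $\{s<0,\ |x|<3\}$, since that would take it into $\M_0$. It therefore converges to a point $p\in\mathscr W$. By the previous paragraph, $p$ lies on the crease.

The metric is $C^1$ up to $\{s=0\}$. Consider the geodesics with initial velocity $-\partial_t$ that start at points just below $p$. As these points tend to $p$, a subsequence converges. The limit is a short timelike geodesic $\mathfrak c$ in $\{s<0\}$, with future endpoint $p$. By \eqref{E:Blowup}, $R\to\infty$ along $\mathfrak c$.

Let $p'\in\mathfrak c$, and let $q'$ be a point of the generator that is sufficiently close to $p$. The coordinate segment from $q'$ to $p'$ is past-directed timelike. It cannot run into $\mathscr W$, because $q'\in\mathscr H$. Hence $p'\in I^-(q)$. We have shown that
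\begin{equation}\label{E:Visible}
\mathfrak c\subset I^-(q)\cap\M_0\qquad\text{for each }q\in\mathscr H\cap\mathscr N,
\end{equation}
where $\mathfrak c$ depends on $q$.

\medskip\noindent\textbf{Step 3: A solution on both sides of the horizon.}
Choose a point $q_0\in\mathscr H\cap\mathscr N$ in the interior of a generator. Let $t_0=t(q_0)$, and let $\Q$ be the complement of $\M_0$ in the slice $\{t=t_0\}$ near $q_0$. We verify the cone condition of Lemma \ref{L:OneSided}.

By achronality, only one generator passes through $q_0$. Limits of generators are generators, so those through nearby points have nearby future-directed tangents $\mathsf n$. There is thus an open convex cone $\Gamma$ of spatial vectors $\zeta$ with $g(\zeta,\mathsf n)<0$ at all points of $\partial\Q$ near $q_0$. A short displacement from such a point in the direction $\zeta$ enters the chronological future of an earlier point of its generator. That future is disjoint from $\M_0$. Hence no segment with direction in $\Gamma$ can leave $\Q$ near $q_0$, as required.

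We apply Lemma \ref{L:OneSided} to the two fundamental forms of the slice and to $(D,B)=(d/\tau,b/\tau)$. We obtain a solution of the constraints near $q_0$ that agrees with the old data on $\M_0$. Using the old lapse and shift, we form reduced data and solve \eqref{E:Reduced}.

By Lemma \ref{L:Propagation}, this gives a smooth solution $u'$ of \eqref{E:EMBI} on a small half-ball $\mathscr B\subset\mathscr N\cap\{t>t_0\}$ centered at $q_0$. By uniqueness in domains of dependence, $u'=u$ on $\mathscr B\cap\M_0$. The generator through $q_0$ continues into $\mathscr B$, so $\mathscr B$ meets both $\mathscr H$ and $\M_0$.

\medskip\noindent\textbf{Step 4: Gluing.}
Define $\M'$ by gluing $(\mathscr B,u')$ to $\M$ along $\iota|_{\mathscr B\cap\M_0}$. We must show that $\M'$ is Hausdorff. If it is not, then there are points $q_n\in\mathscr B\cap\M_0$ such that $q_n\to q\in\mathscr B\cap\mathscr H$ and $\iota(q_n)$ converges in $\M$.

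Choose $q_+\in\M$ in the chronological future of $\lim\iota(q_n)$. By \eqref{E:Visible}, each point of $\mathfrak c$ lies in the past of $q_n$ for large $n$. Hence $\iota(\mathfrak c)$ lies in the part of $J^-(q_+)$ to the future of the initial hypersurface. This set is compact, because $\M$ is globally hyperbolic. But $R$ is unbounded on $\mathfrak c$, which is a contradiction.

This proves (ii). Part (iii) follows from \eqref{E:Visible}, applied to any $q\in\mathscr B\cap\mathscr H$. \hfill$\qed$

\subsection{Proof of Theorem \ref{T:SCC}}
By cutting off vector potentials, we obtain compactly supported, Euclidean divergence-free fields $\widetilde D$ and $\widetilde B$ that equal $\bar D$ and $\bar B$ on $\{|x|\le6\}$. These already provide the finite-energy MBI data mentioned in the introduction. After adding a distant translate of $(-\widetilde D,\widetilde B)$, we may assume that $\int\widetilde D\times\widetilde B\,\rd x=0$.

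Let $\varkappa>0$ be small, and let $(\mathbb LW)_{ij}\eqdef\partial_iW_j+\partial_jW_i-\frac23\delta_{ij}\partial_lW_l$. We look for data of the form
\[
\gamma=\phi^4\um,\qquad K=\phi^{-2}\mathbb LW,\qquad (D,B)=\phi^{-6}(\widetilde D,\widetilde B).
\]
The divergence constraints then hold. In Euclidean notation, the other two constraints become
\begin{gather*}
\partial_i(\mathbb LW)_{ij}=-\varkappa(\widetilde D\times\widetilde B)_j,\qquad -8\Delta\phi=\phi^{-7}|\mathbb LW|^2+2\varkappa\phi^5(h-1),\\
h^2=1+\phi^{-8}\big(|\widetilde D|^2+|\widetilde B|^2\big)+\phi^{-16}|\widetilde D\times\widetilde B|^2 .
\end{gather*}
The first equation is elliptic with constant coefficients, and its source has mean zero. Its decaying solution satisfies $|\mathbb LW|\le C\varkappa(1+|x|)^{-3}$.

For $|\phi-1|\le1/2$, the right-hand side of the second equation and its $\phi$-derivative are therefore $O(\varkappa(1+|x|)^{-6})$. Inverting $\Delta$ and applying the contraction principle in $L^\infty$, we obtain a solution. By elliptic regularity, it is smooth and $\phi-1=O(\varkappa)$ in $C^\ell$. At infinity, $\phi=1+M_\varkappa/(2|x|)+O(|x|^{-2})$, with $0<M_\varkappa\le C\varkappa$.

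For small $\varkappa$, these data satisfy \eqref{E:Open}, which is an open condition in $C^\ell_{loc}$. Theorem \ref{T:Main} thus applies to all nearby data. Finally, the scaling $(g,\Far)\mapsto(\varkappa g,\varkappa\Far)$ sets the coupling constant equal to $1$ and gives $M_{ADM}=\sqrt\varkappa\,M_\varkappa=O(\varkappa^{3/2})$. \hfill$\qed$

\appendix
\section{A Fuchsian Existence Lemma}
The following lemma was used in Section \ref{S:Beyond}. The argument is a standard one in Fuchsian theory; compare \cite{Re}.

\begin{lemma}\label{L:Fuchsian}\textbf{(Solutions that vanish to infinite order)}
Let $A^\lambda(s,x,r)$ and $\mathsf H(s,x,r)$ be smooth for $0<s\le s_0$, $x\in\mathbb{T}^3$, and $|r|\le s^2$. Assume the following.
\begin{itemize}
\item The $A^\lambda$ are symmetric and bounded, and $A^0$ is uniformly positive.
\item Every derivative of $A^\lambda$ and $\mathsf H$ is bounded by a power of $1/s$.
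\item $|\partial_{s,x,r}A^\lambda|+|\partial_r\mathsf H|\le C/s$.
\item $\mathsf H(s,x,0)$ and all its derivatives are $O(s^\infty)$.
\end{itemize}
Then on some interval $0<s\le s_1$, the system $A^\lambda\partial_\lambda r=\mathsf H$ has a smooth solution that is $O(s^\infty)$ together with all its derivatives.
\end{lemma}

\begin{proof}
We solve with $r=0$ at $s=s'>0$, under the bootstrap assumption $\|r(s)\|_{C^1(\mathbb{T}^3)}\le s^p$, where $p\ge2$. Then $\partial_sr$ is bounded, so the first derivatives of $A^\lambda(s,x,r(s,x))$ are $O(1/s)$. Let $e_l$ be the $A^0$-weighted $L^2$ norm of the spatial derivatives of $r$ of order $l$. The energy identity and the Moser inequalities give
\[
\frac{de_l}{ds}\le C_l\big(s^{-1}+s^{-p_l}\|r\|_{C^1}\big)e_l+C_ls^{-p_l}\sum_{l'<l}e_{l'}+O(s^\infty),
\]
where the exponents $p_l$ do not depend on $p$.

Take $p\ge p_0,\dots,p_3$. Gronwall's lemma and induction give $e_0,\dots,e_3=O(s^\infty)$, uniformly in $s'$. By Sobolev embedding, this improves the bootstrap assumption on $[s',s_1]$, with $s_1$ independent of $s'$. It also shows that $\|r\|_{C^1}=O(s^\infty)$. The same inequality then gives $e_l=O(s^\infty)$ for all $l$, and the equation controls the $s$-derivatives. A subsequence converges as $s'\downarrow0$.
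\end{proof}

\begin{thebibliography}{SHLW16}

\bibitem[AS22]{AS} L. Abbrescia and J. Speck, \emph{The emergence of the singular boundary from the crease in 3D compressible Euler flow}, arXiv:2207.07107.

\bibitem[Ali89]{Al89} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations \textbf{14} (1989), 173--230.

\bibitem[Ali99]{Al99} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. \textbf{149} (1999), 97--127.

\bibitem[BB83]{BB} I. Bia{\l}ynicki-Birula, \emph{Nonlinear electrodynamics: variations on a theme by Born and Infeld}, Quantum Theory of Particles and Fields, World Scientific, 1983, 31--48.

\bibitem[Boi70]{Bo} G. Boillat, \emph{Nonlinear electrodynamics: Lagrangians and equations of motion}, J. Math. Phys. \textbf{11} (1970), 941--951.

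\bibitem[BI34]{BI} M. Born and L. Infeld, \emph{Foundations of the new field theory}, Proc. Roy. Soc. London A \textbf{144} (1934), 425--451.

\bibitem[Bre04]{Br} Y. Brenier, \emph{Hydrodynamic structure of the augmented Born-Infeld equations}, Arch. Ration. Mech. Anal. \textbf{172} (2004), 65--91.

\bibitem[BY05]{BY} Y. Brenier and W.-A. Yong, \emph{Derivation of particle, string, and membrane motions from the Born-Infeld electromagnetism}, J. Math. Phys. \textbf{46} (2005), 062305.

\bibitem[BSV23]{BSV} T. Buckmaster, S. Shkoller, and V. Vicol, \emph{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. \textbf{76} (2023), 2073--2191.

\bibitem[CBG69]{CBG} Y. Choquet-Bruhat and R. Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. \textbf{14} (1969), 329--335.

\bibitem[Chr84]{Ch84} D. Christodoulou, \emph{Violation of cosmic censorship in the gravitational collapse of a dust cloud}, Comm. Math. Phys. \textbf{93} (1984), 171--195.

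\bibitem[Chr94]{Ch94} D. Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. \textbf{140} (1994), 607--653.

\bibitem[Chr99a]{Ch99a} D. Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. \textbf{149} (1999), 183--217.

\bibitem[Chr99b]{Ch99b} D. Christodoulou, \emph{On the global initial value problem and the issue of singularities}, Classical Quantum Gravity \textbf{16} (1999), A23--A35.

\bibitem[Chr07]{Ch07} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, European Mathematical Society, 2007.

\bibitem[CK93]{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem[DL17]{DL} M. Dafermos and J. Luk, \emph{The interior of dynamical vacuum black holes I: The $C^0$-stability of the Kerr Cauchy horizon}, arXiv:1710.01722.

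\bibitem[EH09]{EH} J. Eggers and J. Hoppe, \emph{Singularity formation for time-like extremal hypersurfaces}, Phys. Lett. B \textbf{680} (2009), 274--278.

\bibitem[FM72]{FM} A. Fischer and J. Marsden, \emph{The Einstein evolution equations as a first-order quasi-linear symmetric hyperbolic system, I}, Comm. Math. Phys. \textbf{28} (1972), 1--38.

\bibitem[Gib01]{Gi} G. W. Gibbons, \emph{Aspects of Born-Infeld theory and string/M-theory}, arXiv:hep-th/0106059.

\bibitem[Kie04]{Ki} M. K.-H. Kiessling, \emph{Electromagnetic field theory without divergence problems. I. The Born legacy}, J. Statist. Phys. \textbf{116} (2004), 1057--1122.

\bibitem[LR10]{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. \textbf{171} (2010), 1401--1477.

\bibitem[LS21]{LS} J. Luk and J. Speck, \emph{The stability of simple plane-symmetric shock formation for 3D compressible Euler flow with vorticity and entropy}, arXiv:2107.03426.

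\bibitem[Maj84]{Ma} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem[MT22]{MT} Y. Mao and Z. Tao, \emph{Localized initial data for Einstein equations}, arXiv:2210.09437.

\bibitem[NS05]{NS} W. Neves and D. Serre, \emph{Ill-posedness of the Cauchy problem for totally degenerate system of conservation laws}, Electron. J. Differential Equations (2005), No. 124.

\bibitem[Ren00]{Re} A. Rendall, \emph{Fuchsian analysis of singularities in Gowdy spacetimes beyond analyticity}, Classical Quantum Gravity \textbf{17} (2000), 3305--3316.

\bibitem[RSR23]{RSR} I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: The exterior solution}, Ann. of Math. \textbf{198} (2023), 231--391.

\bibitem[Ser04]{Se} D. Serre, \emph{Hyperbolicity of the nonlinear models of Maxwell's equations}, Arch. Ration. Mech. Anal. \textbf{172} (2004), 309--331.

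\bibitem[She26]{Sh} D. Shen, \emph{Global stability of Minkowski spacetime with borderline decay}, arXiv:2611.36865.

\bibitem[SV23]{SV} S. Shkoller and V. Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, arXiv:2310.08564.

\bibitem[Spe12]{Sp12} J. Speck, \emph{The nonlinear stability of the trivial solution to the Maxwell-Born-Infeld system}, J. Math. Phys. \textbf{53} (2012), 083703.

\bibitem[Spe14]{Sp14} J. Speck, \emph{The global stability of the Minkowski spacetime solution to the Einstein-nonlinear electromagnetic system in wave coordinates}, preprint (2010); published in Anal. PDE \textbf{7} (2014), 771--901.

\bibitem[Spe17]{Sp18} J. Speck, \emph{Shock formation for 2D quasilinear wave systems featuring multiple speeds: Blowup for the fastest wave, with non-trivial interactions up to the singularity}, arXiv:1701.06728.

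\bibitem[SHLW16]{SHLW} J. Speck, G. Holzegel, J. Luk, and W. Wong, \emph{Stable shock formation for nearly simple outgoing plane symmetric waves}, arXiv:1601.01303.

\bibitem[Wal84]{Wa} R. Wald, \emph{General relativity}, University of Chicago Press, 1984.

\bibitem[YSM73]{YSM} P. Yodzis, H.-J. Seifert, and H. M\"uller zum Hagen, \emph{On the occurrence of naked singularities in general relativity}, Comm. Math. Phys. \textbf{34} (1973), 135--148.

\end{thebibliography}
\end{document}
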